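\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=1.2in,top=1in,right=1.2in,bottom=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}
\title[Kodaira vanishing in Picard number one]{Failure of Kodaira vanishing for Fano varieties of\\ Picard number one and factorial terminal singularities}
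\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth Fano variety in characteristic $p>0$. Kodaira vanishing holds on $X$ in dimension at most three, and examples of Lauritzen--Rao and Totaro show that it can fail in higher dimensions. Those examples all have Picard number at least two. We show that Kodaira vanishing also fails in Picard number one, for every $p$ and every value of the Fano index. The failure persists under deformation, so our varieties do not lift to characteristic zero. Taking cones, we obtain isolated factorial terminal singularities of depth two in every positive characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth Fano variety over an algebraically closed field $k$, and let $A$ be an ample line bundle on $X$. In characteristic zero, Kodaira's theorem gives
\begin{equation}
\label{eq.Kodaira}
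H^i(X,\omega_X\otimes A)=0\qquad\text{for all } i>0.
\end{equation}
In characteristic $p>0$ this remains true when $\dim X\leq 3$; the threefold case was completed by Kawakami and Tanaka \cite{KT}, following \cite{SB}. In higher dimensions it is false. Lauritzen and Rao found a counterexample in characteristic two \cite{LR} (see also \cite{Kov}), and Totaro found counterexamples in every characteristic \cite{Tot19}.

These counterexamples are homogeneous spaces with non-reduced stabilizers, and they have Picard number at least two. Homogeneous spaces leave little room in Picard number one: with a single exception in characteristic two, they are the usual varieties $G/P$ \cite{Mac}, on which \eqref{eq.Kodaira} holds. To our knowledge, it has remained open whether \eqref{eq.Kodaira} holds for all smooth Fano varieties of Picard number one. We show that it does not, in any positive characteristic.

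\begin{mainthm*}[Theorem \ref{thm.Main}]
Let $k$ be algebraically closed of characteristic $p>0$. Put $q=p$ if $p$ is odd and $q=4$ if $p=2$. For every integer $\iota\geq 1$ there is a smooth projective variety $X$ over $k$ of dimension $3(q+\iota-1)$, with a very ample line bundle $\O_X(1)$, such that
\[
\Pic X=\bZ\cdot\O_X(1),\qquad \omega_X\cong\O_X(-\iota),\qquad H^1\big(X,\O_X(q-1)\big)\neq 0.
\]
Moreover, $H^i(X,\O_X)=0$ for $i>0$, and $X$ does not lift to characteristic zero.
\end{mainthm*}

\noindent
For odd $p$, the choice $\iota=1$ gives a counterexample of dimension $3p$ whose Picard group is generated by $\omega_X$. For any $p$, the choice $\iota=q-1$ gives $H^1(X,\omega_X^{-1})\neq0$. The varieties are explicit. Put $m=q+\iota+3$ and represent points of the Grassmannian $\mathrm{Gr}(3,m)$ by $3\times m$ matrices $(z_{ji})$. Then $X$ is defined by
\[
\sum_{i=1}^m g_i\, z_{ji}^{\,q}=0\qquad (j=1,2,3),
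\]
where the $g_i$ are general linear combinations of the maximal minors.

These equations are a section of the Frobenius pullback of the tautological quotient bundle, twisted by $\O(1)$. The twist makes the bundle positive enough for Bertini and Lefschetz arguments to apply. The Frobenius pullback produces an $H^2$ in one term of the Koszul complex, and no other term can cancel it. Because the Picard group is cyclic, cones over $X$ give the following.

\begin{corollary*}[Corollary \ref{cor.Cone}]
In every positive characteristic there is an isolated factorial terminal singularity of depth two and dimension $3q+4$. In particular, it is not Cohen--Macaulay.
\end{corollary*}

\noindent
Terminal singularities that are not Cohen--Macaulay were already known for all $p$. However, the cones in \cite{Tot19} are not $\bQ$-factorial, and the linear quotients in \cite{Yas} are not isolated. For $p\leq5$ there are also isolated quotient examples of dimension three \cite{Tot19,Tot24}.

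The idea of violating \eqref{eq.Kodaira} with Frobenius pullbacks of tautological bundles comes from \cite{LR,Tot19}, where the bundles are projectivized; we take zero loci instead. The resolution in Lemma \ref{lem.Hooks} is well known in modular representation theory (see \cite[Section 4]{FS}), and the Lefschetz argument in Lemma \ref{lem.Pic} is due to Sommese \cite{Som}.

\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $q$ is as in the Main Theorem. Thus $q\geq3$. The pullback of a vector bundle $U$ by the $q$-th power absolute Frobenius is denoted $U^{(q)}$. A sheaf is \emph{acyclic} if all of its cohomology vanishes, including $H^0$. Grassmannians and projective bundles parametrize quotients.

All representations are finite dimensional and rational. If $U$ has rank $a$ and $M$ is a representation of $\GL_a$, we write $M(U)$ for the associated vector bundle. This construction is exact in $M$. The bundle $U^{(q)}$ is associated to a Frobenius twist of the standard representation, whose weights are the permutations of $(q,0,\dots,0)$.

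\begin{definition}
Let $\lambda\in\bZ^a$ be \emph{dominant}, that is, $\lambda_1\geq\dots\geq\lambda_a$.
\begin{enumerate}
\item For a vector bundle $U$ of rank $a$, let $\Fl(U)$ be the bundle of complete flags $U=U_a\twoheadrightarrow\dots\twoheadrightarrow U_1\twoheadrightarrow U_0=0$, with projection $\pi$ to the base. Set
\[
L_i=\ker(U_i\to U_{i-1}),\qquad L_\lambda=L_1^{\lambda_1}\otimes\dots\otimes L_a^{\lambda_a}.
\]
\item The \emph{induced module} $\nabla_\lambda$ is the representation $H^0(\Fl(k^a),L_\lambda)$ of $\GL_a$.
\end{enumerate}
\end{definition}

Dominant weights are ordered by dominance. If $\mu\leq\lambda$, then $\mu$ and $\lambda$ have the same coordinate sum, $\mu_1\leq\lambda_1$, and $\mu_a\geq\lambda_a$. We need the following standard facts.

\begin{proposition}
\label{prop.Basic}
Let $Y$ be the Grassmannian of rank $a$ quotients of $k^{a+b}$, with tautological quotient $U$ and $\O(1)=\det U$. Let $\lambda\in\bZ^a$ be dominant.
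\begin{enumerate}
\item We have $\pi_*L_\lambda=\nabla_\lambda(U)$ and $R^i\pi_*L_\lambda=0$ for $i>0$. \cite[II.4.5]{Jan}.
\item The module $\nabla_\lambda$ has a simple submodule $D_\lambda$ of highest weight $\lambda$, and the composition factors of $\nabla_\lambda/D_\lambda$ are of the form $D_\mu$ with $\mu<\lambda$. Every simple module is some $D_\lambda$. The character of $\nabla_\lambda$ is the Schur function $s_\lambda$. \cite[II.2.2--2.4, II.5.10]{Jan}.
\item If $\lambda_a\geq0$, then $H^0(Y,\nabla_\lambda(U))\neq0$ and $H^i(Y,\nabla_\lambda(U))=0$ for $i>0$. \cite[II.2.6, II.4.5]{Jan}, applied to $\GL_{a+b}$.
\item We have $\omega_Y=\O(-a-b)$, and the Pl\"ucker embedding is projectively normal and arithmetically Cohen--Macaulay \cite{Hoc}. Hence $\O(t)$ is acyclic for $-a-b<t<0$ and has no higher cohomology for $t\geq0$.
\end{enumerate}
\end{proposition}

The bundles $U$ and $U^\vee$ have the same flag bundle, with the $L_i$ inverted and listed in reverse order. Therefore (1) gives
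\begin{equation}
\label{eq.Twist}
\nabla_\lambda(U)(t)=\nabla_{(\lambda_1+t,\dots,\lambda_a+t)}(U),\qquad
\nabla_\lambda(U^\vee)=\nabla_{(-\lambda_a,\dots,-\lambda_1)}(U).
\end{equation}

\section{Cohomology of Frobenius pullbacks}

Bott's theorem fails in positive characteristic, but the following part of it survives.

\begin{lemma}
\label{lem.Vanishing}
Let $Y$, $U$, $a$ and $b$ be as in Proposition \ref{prop.Basic}.
\begin{enumerate}
\item If $\lambda$ is dominant and $\lambda_a<0$, then $H^i(Y,\nabla_\lambda(U))=0$ for $i<b$. If also $\lambda_a\geq-b$, then $\nabla_\lambda(U)$ is acyclic.
\item If every weight of a representation $M$ has negative coordinate sum, then $H^i(Y,M(U))=0$ for $i<b$. If also every coordinate of every weight is at least $-b$, then $M(U)$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop.Basic}(1), the cohomology of $\nabla_\lambda(U)$ is that of $L_\lambda$ on $\Fl(U)$. Forgetting $U_a$ exhibits $\Fl(U)$ as the $\bP^b$-bundle of rank one quotients of $\ker(k^{a+b}\to U_{a-1})$. The line bundle $L_\lambda$ restricts to $\O(\lambda_a)$ on its fibers. The Leray spectral sequence now gives (1).

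For (2) we may assume that $M=D_\lambda$, where $\lambda$ has negative sum, and where $\lambda_a\geq-b$ in the second assertion. Both conditions pass to dominant weights $\mu<\lambda$, of which there are finitely many. Since $\lambda_a<0$, part (1) applies to $\nabla_\lambda$. We conclude by induction on $\lambda$, using Proposition \ref{prop.Basic}(2) and the exact sequence
\begin{equation}
\label{eq.Devissage}
H^{i-1}\big(Y,(\nabla_\lambda/D_\lambda)(U)\big)\to H^i\big(Y,D_\lambda(U)\big)\to H^i\big(Y,\nabla_\lambda(U)\big).\qedhere
\end{equation}
\end{proof}

\begin{lemma}
\label{lem.Hooks}
Suppose that $p\geq3$ and that $U$ is a vector bundle of rank three. Then there is an exact sequence
\[
0\to U^{(p)}\to\nabla_{(p,0,0)}(U)\to\nabla_{(p-1,1,0)}(U)\to\nabla_{(p-2,1,1)}(U)\to0.
\]
\end{lemma}

\begin{proof}
It is enough to construct the corresponding sequence of representations of $\GL(W)$, where $W=k^3$. Let $C^i=\Sym^{p-i}W\otimes\bigwedge^iW$ be the degree $p$ part of the de Rham complex of $\Sym W$. Let $\kappa:C^i\to C^{i-1}$ be contraction with the Euler vector field, and let $K^i\subseteq C^i$ be its kernel. Then $K^3=0$, and
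\[
K^i=H^0\big(\bP(W),\Omega^i(p)\big)\qquad(i=0,1,2).
\]
The bundles $\Omega^1(1)$ and $\Omega^2(2)$ on $\bP(W)$ are the pushforwards from $\Fl(W)$ of $L_2$ and $L_2\otimes L_3$. So $K^0$, $K^1$, $K^2$ are the three induced modules in the statement.

Since $d\kappa+\kappa d=p=0$ on $C^\bullet$, the $K^i$ form a subcomplex. The Koszul complex $(C^\bullet,\kappa)$ is exact, so $\kappa$ gives a short exact sequence of complexes
\[
0\to K^\bullet\to C^\bullet\to K^\bullet[-1]\to0.
\]
By the Cartier isomorphism, $H^0(C^\bullet)$ and $H^1(C^\bullet)$ are both the Frobenius twist of $W$, spanned respectively by the classes $w^p$ and $w^{p-1}dw$, and $H^2(C^\bullet)=0$. Thus $H^0(K^\bullet)=H^0(C^\bullet)$, and we have an exact sequence
\[
0\to H^1(K^\bullet)\to H^1(C^\bullet)\xrightarrow{\ \kappa\ }H^0(K^\bullet)\to H^2(K^\bullet)\to0.
\]
The middle map sends $w^{p-1}dw$ to $w^p$, so it is bijective. Hence $H^1(K^\bullet)=H^2(K^\bullet)=0$.
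\end{proof}

For the rest of the paper, fix $\iota\geq1$ and set
\[
r=q+\iota\geq4,\qquad m=r+3.
\]
Let $\bG$ be the Grassmannian of rank three quotients of $V=k^m$. It has dimension $3r$ and carries the tautological sequence $0\to S\to V\otimes\O\to Q\to0$, with $\det Q=\det S^\vee=\O(1)$. Lemma \ref{lem.Vanishing} applies to $Q$ with $(a,b)=(3,r)$, and to $S^\vee$ with $(a,b)=(r,3)$. Put
\[
N=h^0\big(\bG,\nabla_{(q-3,q-3,0)}(Q)\big),
\]
which is positive by Proposition \ref{prop.Basic}(3).

\begin{theorem}
\label{thm.Cohomology}
The bundle $Q^{(q)}(-3)$ is acyclic. The bundle $B=(Q^\vee)^{(q)}(q-2)$ satisfies
\[
h^0(\bG,B)=0,\qquad \chi(\bG,B)=N,\qquad h^2(\bG,B)\geq N.
\]
If $p$ is odd, then $H^i(\bG,B)=0$ for all $i\neq2$.
\end{theorem}

\begin{proof}
First let $p$ be odd, so that $q=p$. By Lemma \ref{lem.Hooks} and \eqref{eq.Twist}, the bundle $Q^{(p)}(-3)$ is resolved by three bundles $\nabla_\lambda(Q)$ with $\lambda_3\in\{-3,-2\}$. These are acyclic by Lemma \ref{lem.Vanishing}(1). Applying Lemma \ref{lem.Hooks} to $Q^\vee$ gives an exact sequence
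\[
0\to B\to\nabla_{(p-2,p-2,-2)}(Q)\to\nabla_{(p-2,p-3,-1)}(Q)\to\nabla_{(p-3,p-3,0)}(Q)\to0.
\]
The two middle terms are acyclic, and the last term has cohomology only in degree zero. So $B$ has cohomology only in degree two, of dimension $N$.

Now let $p=2$ and $q=4$. The weights defining $Q^{(4)}(-3)$ are the permutations of $(1,-3,-3)$, so this bundle is acyclic by Lemma \ref{lem.Vanishing}(2). The weights defining $B$ are the three permutations of $(2,2,-2)$, so $B=D_{(2,2,-2)}(Q)$. The dominant weights up to this one form the chain
\[
\mu^0=(1,1,0)\ <\ \mu^1=(2,0,0)\ <\ \mu^2=(2,1,-1)\ <\ \mu^3=(2,2,-2).
\]
The bundles $\nabla_{\mu^j}(Q)$ have no higher cohomology for $j=0,1$, and they are acyclic for $j=2,3$. Induction on $j$ using \eqref{eq.Devissage} shows that $H^i(\bG,D_{\mu^j}(Q))=0$ for $i>j$. Thus $H^i(\bG,B)=0$ for $i>3$. Also $H^0(\bG,B)=0$, because $B\subseteq\nabla_{\mu^3}(Q)$.

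In three variables we have $x^4+y^4+z^4=s_{(4,0,0)}-s_{(3,1,0)}+s_{(2,1,1)}$. After dualizing and twisting, this becomes
\[
[B]=[\nabla_{\mu^3}(Q)]-[\nabla_{\mu^2}(Q)]+[\nabla_{\mu^0}(Q)]
\]
in the Grothendieck group of $\bG$. Hence $N=\chi(B)=h^2(B)-h^1(B)-h^3(B)\leq h^2(B)$.
\end{proof}

\section{The existence of counterexamples of Picard number one}

Consider the rank three bundle $E=Q^{(q)}(1)$ on $\bG$, whose determinant is $\O(q+3)$. Pulling back $V\otimes\O\to Q$ by Frobenius and twisting gives a surjection $\O(1)^{\oplus m}\to E$. In particular $E$ is ample. Let $\sigma\in H^0(\bG,E)$ be the image of a general element $g\in H^0(\bG,\O(1))^{\oplus m}$, and let $X\subseteq\bG$ be the zero scheme of $\sigma$.

\begin{lemma}
\label{lem.Smooth}
The scheme $X$ is a smooth connected variety of dimension $3r-3$, and $\omega_X\cong\O_X(-\iota)$. For $t\in\{0,1\}$, the restriction map $H^i(\bG,\O(t))\to H^i(X,\O_X(t))$ is bijective for every $i$.
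\end{lemma}

\begin{proof}
Since $\O(1)$ is very ample, $H^0(\bG,\O(1))^{\oplus m}$ surjects onto $E/\mathfrak m_x^2E$ for every closed point $x$. So the tuples $g$ for which $\sigma(x)=0$ and $d\sigma_x:T_x\bG\to E(x)$ is not surjective form a subset of codimension $3+(3r-2)$. This exceeds $\dim\bG$. Hence for general $g$, the scheme $X$ is smooth of pure codimension three or empty. In either case the Koszul complex
\begin{equation}
\label{eq.Koszul}
0\to\textstyle\bigwedge^3E^\vee\to\bigwedge^2E^\vee\to E^\vee\to\O_\bG\to\O_X\to0
\end{equation}
is exact. Adjunction gives $\omega_X\cong\O_X(q+3-m)=\O_X(-\iota)$.

We claim that $(\bigwedge^jE^\vee)(t)=(\bigwedge^jQ^\vee)^{(q)}(t-j)$ is acyclic for $j\in\{1,2,3\}$ and $t\in\{0,1\}$. For $j=3$ this is $\O(t-q-3)$, and $0<q+3-t<m$. For $j=1$, and for $(j,t)=(2,1)$, the weights have negative sum and their coordinates are at least $-q-1\geq-r$. So Lemma \ref{lem.Vanishing}(2) applies.

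For the remaining case $(j,t)=(2,0)$, take the Frobenius pullback of the exact sequence
\[
0\to\textstyle\bigwedge^2Q^\vee\to\bigwedge^2V^\vee\otimes\O\to V^\vee\otimes S^\vee\to\Sym^2S^\vee\to0
\]
and twist it by $\O(-2)$. The last three terms become direct sums of the bundles $(\Sym^iS^\vee)^{(q)}(-2)$ with $0\leq i\leq2$. The corresponding weights of $\GL_r$ have sum $qi-2r<0$ and coordinates at least $-2$. These bundles are therefore acyclic, by Lemma \ref{lem.Vanishing}(2) for $S^\vee$.

The claim and \eqref{eq.Koszul} prove the assertion on cohomology. In particular $H^0(X,\O_X)=k$, so $X$ is nonempty and connected.
\end{proof}

The Lefschetz argument determines $\Pic X$ only up to a finite $p$-group. We therefore rule out $p$-torsion and $p$-divisibility separately.

\begin{lemma}
\label{lem.Pic}
We have $H^0(X,\Omega^1_X)=0$ and $\Pic X=\bZ\cdot\O_X(1)$.
\end{lemma}

\begin{proof}
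\emph{Step 1: there are no one-forms.} We have the conormal sequence
\[
0\to E^\vee|_X\to\Omega^1_\bG|_X\to\Omega^1_X\to0,
\]
and $\Omega^1_\bG=S\otimes Q^\vee$ is a subbundle of $V\otimes Q^\vee$. So it suffices to prove that $H^0(X,Q^\vee|_X)=0$ and $H^1(X,E^\vee|_X)=0$. By \eqref{eq.Koszul}, these follow from
\[
H^j\big(\bG,\textstyle\bigwedge^jE^\vee\otimes Q^\vee\big)=0
\quad\text{and}\quad
H^{j+1}\big(\bG,\textstyle\bigwedge^jE^\vee\otimes E^\vee\big)=0
\qquad(0\leq j\leq3).
\]
All weights here have negative sum, so Lemma \ref{lem.Vanishing}(2) gives vanishing in degrees less than $r$. Since $r\geq4$, the only group left is $H^4(\bG,\bigwedge^3E^\vee\otimes E^\vee)$ when $r=4$. In that case $p=q=3$ and $m=7$, so $\bigwedge^3E^\vee\otimes E^\vee=(Q^\vee)^{(3)}\otimes\omega_\bG$. The group is Serre dual to $H^8(\bG,Q^{(3)})$, which vanishes by Lemma \ref{lem.Hooks} and Proposition \ref{prop.Basic}(3).

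\emph{Step 2: primes $\ell\neq p$.} View $\sigma$ as a section of the ample line bundle $\O_{\bP(E)}(1)$. The locus where this section does not vanish is affine of dimension $3r+2$, and it is an $\mathbb A^2$-bundle over $\bG\setminus X$. By Artin vanishing \cite[VI.7.2]{Mil}, we have $H^i_{\text{\'et}}(\bG\setminus X,\bZ/\ell)=0$ for $i>3r+2$. By Poincar\'e duality, $H^i_c(\bG\setminus X,\mu_\ell)=0$ for $i<3r-2$, and in particular for $i\leq3$.

Restriction from $\bG$ to $X$ is therefore bijective on $H^1(-,\mu_\ell)$ and $H^2(-,\mu_\ell)$. So $H^1(X,\mu_\ell)=0$, and $H^2(X,\mu_\ell)$ is generated by $c_1(\O_X(1))$. By the Kummer sequence, $\Pic X$ has no $\ell$-torsion and $\Pic X/\ell\Pic X$ is generated by $\O_X(1)$.

Since $H^1(X,\O_X)=0$, the group $\Pic X$ is the N\'eron--Severi group, which is finitely generated. It follows that $\Pic X/\bZ\cdot\O_X(1)$ is a finite $p$-group.

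\emph{Step 3: the prime $p$.} Because $H^0(X,\O_X^\times)=k^\times$ is $p$-divisible, the $p$-torsion in $\Pic X$ is $H^0(X,\O_X^\times/\O_X^{\times p})$. This group embeds in $H^0(X,\Omega^1_X)=0$ by $d\log$. Hence $\Pic X$ is infinite cyclic, and $\O_X(1)\cong L^{p^c}$ for a generator $L$ and some $c\geq0$.

Fix a rank two quotient of $V$. The rank three quotients through which it factors form a linear space $\bP^r\subseteq\bG$, on which $Q$ is an extension of $\O^{\oplus2}$ by $\O(1)$. Choose a linear subspace $P\cong\bP^4$ of this $\bP^r$. Then $E|_P$ is an extension of $\O(1)^{\oplus2}$ by $\O(q+1)$. The pullback of the class $[P]$ to the Chow group of $X$ is a one-cycle, on which $\O_X(1)$ has degree
\[
\int_Pc_1(\O(1))\,c_3(E)=q+1.
\]
Thus $p^c$ divides $q+1$, and $c=0$.
\end{proof}

We can now assemble the proof of the Main Theorem.

\begin{theorem}
\label{thm.Main}
The variety $X$ is a smooth Fano variety of dimension $3(q+\iota-1)$ with $\Pic X=\bZ\cdot\O_X(1)$, $\omega_X\cong\O_X(-\iota)$, and $H^i(X,\O_X)=0$ for $i>0$. It has the following further properties.
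\begin{enumerate}
\item For the very ample line bundle $A=\O_X(q-1+\iota)$, we have
\[
h^1(X,\omega_X\otimes A)=h^1\big(X,\O_X(q-1)\big)\geq N>0,
\]
and $h^1(X,\omega_X\otimes A)=N$ if $p$ is odd.
\item Let $R$ be a complete discrete valuation ring with residue field $k'\supseteq k$, and let $\mathcal X$ be a flat proper $R$-scheme with closed fiber $X_{k'}$. Then Kodaira vanishing fails on the generic fiber of $\mathcal X$.
\item The variety $X$ is not the closed fiber of a flat proper scheme over any Noetherian local domain of characteristic zero.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions are Lemmas \ref{lem.Smooth} and \ref{lem.Pic}. Let $I$ be the ideal sheaf of $X$ in $\bG$. Since $\bigwedge^2E^\vee\cong E\otimes(\det E)^{-1}$, twisting \eqref{eq.Koszul} by $\O(q-1)$ gives an exact sequence
\[
0\to\O(-4)\to Q^{(q)}(-3)\to B\to I(q-1)\to0.
\]
The first term is acyclic because $m>4$, and the second is acyclic by Theorem \ref{thm.Cohomology}. Thus $I(q-1)$ has the same cohomology as $B$. As $\O_\bG(q-1)$ has no higher cohomology, we obtain
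\[
H^1\big(X,\O_X(q-1)\big)\cong H^2\big(\bG,I(q-1)\big)\cong H^2(\bG,B).
\]
Part (1) now follows from Theorem \ref{thm.Cohomology}.

For (2), put $h=h^0(\bG,\O(q-1))$. The same computation gives
\[
\chi\big(X,\O_X(q-1)\big)=h-N\qquad\text{and}\qquad H^0\big(\bG,I(q-1)\big)=0.
\]
Since $\bG$ is projectively normal, the second equality shows that products of $q-1$ Pl\"ucker coordinates span a subspace of $H^0(X,\O_X(q-1))$ of dimension $h$.

The scheme $\mathcal X$ is smooth over $R$. Since $H^2(X,\O_X)=0$, the line bundle $\O_X(1)$ lifts to every infinitesimal neighborhood of the closed fiber. By Grothendieck's existence theorem it extends to an ample line bundle $\mathcal L$ on $\mathcal X$. By Lemma \ref{lem.Smooth} we have $H^1(X,\O_X(1))=0$, so every section of $\O_X(1)$ lifts to $\mathcal L$.

Products of such sections then lift as well. Hence the image of the free $R$-module $H^0(\mathcal X,\mathcal L^{q-1})$ in $H^0(X_{k'},\O(q-1))$ has dimension at least $h$, and so this module has rank at least $h$. On the generic fiber $\mathcal X_\eta$ we conclude that
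\[
h^0(\mathcal X_\eta,\mathcal L^{q-1})\ \geq\ h\ >\ h-N\ =\ \chi(\mathcal X_\eta,\mathcal L^{q-1}).
\]
Therefore $\mathcal L^{q-1}$ has nonzero higher cohomology on $\mathcal X_\eta$. The line bundle $\mathcal L^{q-1}\otimes\omega_{\mathcal X/R}^{-1}$ is ample on the closed fiber, hence on $\mathcal X_\eta$. This proves (2).

Finally, a Noetherian local domain of characteristic zero with residue field $k$ is dominated by a complete discrete valuation ring of characteristic zero. After base change, a lifting as in (3) would by (2) contradict Kodaira's theorem.
\end{proof}

\begin{corollary}
\label{cor.Cone}
The section ring $T=\bigoplus_{t\geq0}H^0(X,\O_X(t))$ is a factorial domain of dimension $3(q+\iota)-2$. The cone $\Spec T$ is smooth away from its vertex and has depth two at the vertex. It is canonical if $\iota=1$ and terminal if $\iota\geq2$.
\end{corollary}

\begin{proof}
We use the standard description of cones \cite[Section 3.1]{Kol}. The ring $T$ is normal, and the complement of the vertex is the complement of the zero section in the total space $Z$ of $\O_X(-1)$. The class group of $T$ is $\Pic X/\bZ\cdot\O_X(1)=0$, so $T$ is factorial.

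The map $Z\to\Spec T$ is a resolution whose only exceptional divisor is the zero section. By adjunction its discrepancy is $\iota-1$, which gives the last assertion. If $\mathfrak m$ is the ideal of the vertex, then
\[
H^2_{\mathfrak m}(T)\cong\bigoplus_{t\in\bZ}H^1\big(X,\O_X(t)\big)\neq0.
\]
Since $T$ is normal, its depth at $\mathfrak m$ is exactly two.
\end{proof}

\begin{remark}
We do not claim that these dimensions are minimal. The smallest variety constructed here is a ninefold in characteristic three, for which $h^1(X,\omega_X^{-2})=1$. In particular, our construction does not decide whether Kodaira vanishing holds for smooth Fano fourfolds.
\end{remark}

\end{document}
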